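\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}\newcommand{\cY}{\mathcal Y}
\newcommand{\cK}{\mathcal K}\newcommand{\cG}{\mathcal G}\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\Vol}{Vol}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\coh}{coh}
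\DeclareMathOperator{\Spec}{Spec}

\title{Discriminant coamoebas and\\ non-commutative crepant resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\v Spenko and Van den Bergh obtained non-commutative crepant resolutions
of Gorenstein toric singularities from the lattice points of a translated
zonotope, under the assumption that the weights are quasi-symmetric.
We determine exactly when this construction works, with no restriction on
the weights, the dimension or the rank of the class group: it does so if
and only if the translation parameter lies outside the closed coamoeba of
the principal $A$-determinant. In that case the same line bundles form a
tilting bundle on every crepant toric stack resolution, projective or not.
The proof removes the corners of the lattice polytope one at a time,
and reduces the problem to configurations with two independent relations.
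\end{abstract}

\section{Introduction}

Non-commutative crepant resolutions were defined by Van den Bergh \cite{VdB}
as algebraic counterparts of crepant resolutions. For a normal Gorenstein
domain $R$, a \emph{non-commutative crepant resolution} (NCCR) is the
endomorphism algebra of a non-zero reflexive $R$-module, required to be
maximal Cohen--Macaulay and of finite global dimension. Every Gorenstein
toric singularity is conjectured to have one. This is known in dimension three
\cite{Br,IU} and for class groups of rank one \cite{VdB}.
See \cite{MS,HN} for recent results and further references.

The main construction available in arbitrary dimension and rank is that of
\v Spenko and Van den Bergh \cite{SV}. It takes the modules of covariants
indexed by the lattice points in a generic translate of a zonotope. They
proved that this gives an NCCR when the weights are \emph{quasi-symmetric},
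that is, when the weights on each line through the origin add up to zero.
Under the same assumption, Halpern-Leistner and Sam \cite{HLS} showed that
these lattice points give a tilting bundle on every generic GIT quotient.
Without quasi-symmetry the construction works in some cases and fails in others,
and the question is what decides between the two.

Let $N$ be a lattice of rank $d$ with dual $M$. A \emph{configuration} is a
finite set of distinct vectors $a_i\in N$, $i\in A$, which span $N_\bR$ and
satisfy $\la u,a_i\ra=1$ for some $u\in M$. We write $\Delta$ for their convex
hull, $\Vol(A)$ for its normalized volume, and $R$ for the coordinate ring of
the affine toric variety of the cone over $\Delta$. The vertices of $\Delta$
are called \emph{corners}. We regard $M$ as a subgroup of $\bZ^A$ by
$m\mapsto(\la m,a_i\ra)_i$, so that $u$ becomes $\one=(1,\dots,1)$.
For $\theta\in\bR^A$, the \emph{window} is
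$$
 W=W_A=\bZ^A\cap\Bigl(\theta+M_\bR+\bigl(-\tfrac14,\tfrac14\bigr)^A\Bigr).
$$
The finite set $W/M$ is the set of lattice points used in \cite{SV,HLS}.
A \emph{circuit} is a primitive $\gamma\in\bZ^A$ with $\sum\gamma_ia_i=0$
whose support is minimal. Put $|\gamma|=\sum|\gamma_i|$. We call $\theta$
\emph{generic} if $\la\gamma,\theta\ra+|\gamma|/4\notin\bZ$ for every circuit.

A triangulation $\cT$ of $\Delta$ with vertices in $A$ gives a smooth toric
Deligne--Mumford stack $X_\cT$, which is proper and crepant over $\Spec R$.
An element $k\in\bZ^A$ gives a line bundle $\cO(k)$ on $X_\cT$, and its
coordinates at the corners give a reflexive $R$-module $R(k)$ of rank one. Set
$$
 T_\theta=\bigoplus_{k\in W/M}\cO(k),\qquad
 \Lambda_\theta=\End_R\Bigl(\bigoplus_{k\in W/M}R(k)\Bigr).
$$

On the other hand, let $E_A$ be the principal $A$-determinant \cite{GKZ}.
It vanishes at $c\in(\bC^\times)^A$ exactly when the truncation of
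$\sum c_iz^{a_i}$ to some face of $\Delta$ has a singular zero in the torus.
Its \emph{closed coamoeba} is the closure of
$\{\arg(c)/2\pi\mid E_A(c)=0\}$ in $\bR^A/\bZ^A$.

We compare five conditions:
\begin{itemize}
\item[(\textbf R)] $\Lambda_\theta$ is an NCCR of $R$.
\item[(\textbf T)] $T_\theta$ is a tilting bundle on $X_\cT$ for every triangulation $\cT$.
\item[(\textbf V)] $\#(W/M)=\Vol(A)$.
\item[(\textbf C)] $\theta$ lies outside the closed coamoeba of $E_A$.
\item[(\textbf L)] (\textbf V) holds for $(B,\theta|_B)$ whenever $B\subset A$
spans $N_\bR$ and has $d+2$ elements.
\end{itemize}

\begin{theorem}\label{th:main}
For any configuration $A$ and any generic $\theta$, these five conditions are equivalent.
\end{theorem}

The link between zonotopes and discriminants has two earlier sources.
Herbst, Hori and Page \cite{HHP} derived grade restriction rules for D-branes
from the position of the theta angle relative to the singular locus, and
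Kite \cite{Ki} studied this locus in the quasi-symmetric case.
In the theory of $A$-hypergeometric functions, (\textbf V) is Beukers'
condition for a basis of Mellin--Barnes solutions \cite{Be}, and its relation to
the discriminant coamoeba for $\#A=d+2$ is the theorem of Nilsson and Passare
\cite{NP,PS}. See \cite{NS2} for discriminant coamoebas in higher dimensions.
The main content of Theorem \ref{th:main} is that these numerical and analytic
conditions force $T_\theta$ to generate the derived category.

\begin{corollary}\label{cr:nccr}
If the closed coamoeba of $E_A$ is not the whole torus, then $R$ has an NCCR
given by a sum of reflexive modules of rank one. It is derived equivalent to
$X_\cT$ for every triangulation $\cT$, regular or not.
\end{corollary}

\begin{corollary}\label{cr:king}
Let $Z$ be the toric stack defined by a lattice triangulation, with vertices
$b_i$, of the boundary of a polytope containing $0$ in its interior.
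Let $A$ consist of $(1,0)$ and the vectors $(1,b_i)$. If the closed coamoeba
of $E_A$ is not the whole torus, then $Z$ has a full strong exceptional
collection of line bundles.
\end{corollary}

The hypothesis of Corollary \ref{cr:nccr} can fail, since \cite{SV} contains
a four-dimensional example with no NCCR of this form. Thus Theorem \ref{th:main}
gives the exact scope of the zonotope construction, but it does not decide
whether NCCRs of other kinds always exist.

We prove generation by induction on $\#A$, removing a corner at each step.
This technique was used for lattice polygons by Ishii and Ueda \cite{IU}.
Here a corner $v$ determines a slab in $M_\bR$, and we have to select those
elements of the window of $A\setminus v$ whose chambers meet the slab.
The categorical Kirwan surjectivity theorem \cite{HL,BFK} achieves this at the
simplices of one triangulation. Condition (\textbf L) carries the result across
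flips to all simplices, and linear programming then gives the global statement.

Sections \ref{sc:windows} and \ref{sc:indep} contain the basic properties of windows.
Section \ref{sc:corner} describes the removal of a corner, and
Section \ref{sc:lp} gives the linear programming lemma.
The inductive step is in Section \ref{sc:induction}, and the case $\#A=d+2$
is in Section \ref{sc:base}. Section \ref{sc:coamoeba} deals with coamoebas.
The proofs are completed in Section \ref{sc:proof}, and
Section \ref{sc:examples} gives examples.
We work over $\bC$, and $\theta$ is generic throughout.

\section{Toric stacks and windows}\label{sc:windows}

\subsection{Equivariant derived categories}

Let $\cK$ be a simplicial complex whose vertices lie in $A$. Put
$$
 U_\cK=\{x\in\bC^A\mid\{i\mid x_i=0\}\in\cK\},\qquad
 D(\cK)=D^b\coh\,[U_\cK/(\bC^\times)^A].
$$
Deleting elements of $A$ which are not vertices of $\cK$ does not change this stack.
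For $k\in\bZ^A$, let $\cO(k)$ be the line bundle of the divisor
$\sum k_i\{x_i=0\}$. These line bundles generate $D(\cK)$, where generation is
always meant in the sense of thick subcategories. The usual formula for toric
cohomology reads
\begin{equation}\label{eq:ext}
 \Ext^p_{D(\cK)}(\cO(k),\cO(l))=\widetilde H^{p-1}(\cK|_I;\bC),
 \qquad I=\{i\mid k_i>l_i\},
\end{equation}
where $\cK|_I$ is the full subcomplex on $I$. We order $\bZ^A$ coordinatewise.

For a triangulation $\cT$ we have $X_\cT=[U_\cT/\Hom(\bZ^A/M,\bC^\times)]$,
and $D(\cT)$ is its torus-equivariant derived category.
The equivariant canonical bundle is $\cO(-\one)$.

A \emph{basis} is a subset $\sigma\subset A$ indexing a basis of $N_\bR$.
Let $p_\sigma$ be the point with $x_i=0$ for $i\in\sigma$ and $x_i=1$ otherwise.
The derived fiber at $p_\sigma$ of an equivariant complex $E$ is graded by
$\bZ^\sigma$, with $\cO(k)$ in degree $k|_\sigma$. The degrees in which this fiber
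has non-zero cohomology are the \emph{weights of $E$ at $\sigma$}.

\subsection{Chambers}

Put $\ell_i(m)=\theta_i+\la m,a_i\ra$. The \emph{chamber} of $k\in\bZ^A$ is the open polytope
$$
 \Pi(k)=\{m\in M_\bR\mid |\ell_i(m)-k_i|<1/4\text{ for all }i\},
$$
and $k\in W$ if and only if $\Pi(k)\neq\emptyset$. Distinct chambers have
disjoint closures. We use the same notation for $k\in\bZ^B$ when $B\subset A$ spans
$N_\bR$. The projection $\bZ^A\to\bZ^B$ sends $W_A$ into $W_B$, and $\theta|_B$ is generic.

The circuits are the facet normals of the image of the cube in $\bR^A/M_\bR$. Hence
\begin{equation}\label{eq:circuit}
 W=\{k\in\bZ^A\mid|\la\gamma,k-\theta\ra|<|\gamma|/4\text{ for every circuit }\gamma\}.
\end{equation}
Since $\sum\gamma_i=0$, the positive entries of $\gamma$ add up to $|\gamma|/2$.
By genericity, equality never occurs in \eqref{eq:circuit}, and $W$ is
unchanged by a small change of $\theta$.

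\begin{lemma}\label{lm:vanishing}
Let $\cT$ be a triangulation.
\begin{enumerate}
\item If $I=\{i\mid\la f,a_i\ra>0\}$ for some $f\in M_\bR$ and $I\neq\emptyset$,
then $\cT|_I$ is contractible.
\item For $k,l\in W$, the complex $\RHom_{D(\cT)}(\cO(k),\cO(l))$ is $\bC$ if $k\le l$,
and is zero otherwise. Moreover $k\le l$ as soon as $k_i\le l_i$ at every corner.
\end{enumerate}
\end{lemma}

\begin{proof}
The convex set $\Delta\cap\{f>0\}$ deformation retracts onto $\cT|_I$, which gives 1.
For 2, take $m\in\Pi(k)$ and $m'\in\Pi(l)$, and put $f=m-m'-u/2$. Then
\begin{equation}\label{eq:sep}
 k_i-l_i-1<\la f,a_i\ra<k_i-l_i .
\end{equation}
So $\{i\mid k_i>l_i\}=\{i\mid\la f,a_i\ra>0\}$, and this set contains a corner
unless it is empty. Now apply \eqref{eq:ext}.
\end{proof}

Let $\cP(W)$ be the homotopy category of bounded equivariant complexes on $\bC^A$
whose terms are finite sums of $\cO(k)$ with $k\in W$. It is idempotent complete.
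Each of its objects is isomorphic to a \emph{minimal} complex, that is, one whose
differential has no non-zero component $\cO(k)\to\cO(k)$.
By Lemma \ref{lm:vanishing}, the restriction $\cP(W)\to D(\cT)$ is fully faithful.
It is therefore an equivalence if $W$ generates $D(\cT)$.

\subsection{Cones}

For $v\in A$, put
$$
 M_v=M\cap a_v^\perp,\qquad W^0=W^0_A=\{k\in\bZ^{A\setminus v}\mid(k,0)\in W\}.
$$
Then $W=\{(k+n\one,n)\mid k\in W^0,\ n\in\bZ\}$, and $W^0/M_v\cong W/M$.

\begin{lemma}\label{lm:cone}
If a triangulation $\cT=v*\cY$ is a cone with apex $v$, then $W$ generates
$D(\cT)$ if and only if $W^0$ generates $D(\cY)$.
\end{lemma}

\begin{proof}
We have $U_\cT=U_\cY\times\bC$. If $W^0$ generates $D(\cY)$, then so does $W^0+n\one$,
so that $W$ generates $\cO(l,n)$ for all $l$ and $n$. Conversely, restrict to
$x_v=0$ and take the part of weight zero for the $v$-th factor of the torus.
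This exact functor sends $\cO(l,n)$ to $\cO(l)$ if $n=0$, and to zero otherwise.
\end{proof}

\begin{lemma}\label{lm:rank}
The $\bZ[M]$-module $K_0(D(\cT))$ has rank $\Vol(A)$. If $\cT=v*\cY$, then the
$\bZ[M_v]$-module $K_0(D(\cY))$ also has rank $\Vol(A)$.
\end{lemma}

\begin{proof}
Filter by torus orbits. The orbit of a simplex $\tau$ contributes a quotient of
$\bZ[\bZ^\tau]$, which is a torsion module unless $\tau$ is maximal. The
contributions of the maximal simplices are independent, because push-forward from a
closed orbit followed by restriction to it is multiplication by the non-zero Koszul class.
Their ranks are $[\bZ^\tau:M]=|\det(a_i)_{i\in\tau}|$ in the first case, and
$[\bZ^\tau:M_v]=|\det(a_i)_{i\in\tau\cup v}|$ in the second.
\end{proof}

\section{Independence of the triangulation}\label{sc:indep}

The argument of this section is the standard one for Calabi--Yau categories.

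\begin{proposition}\label{pr:indep}
For any single triangulation $\cT$, the following are equivalent:
\begin{enumerate}
\item $W$ generates $D(\cT)$.
\item $T_\theta$ is a tilting bundle on $X_\cT$.
\item $\Lambda_\theta$ is an NCCR of $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $X=X_\cT$ and $T=T_\theta$. Lemma \ref{lm:vanishing} gives
$\RHom_X(T,T)=\Lambda_\theta$. The morphism $X\to\Spec R$ is proper and both
canonical sheaves are trivial, so Grothendieck duality gives
\begin{equation}\label{eq:duality}
 \RHom_R(\RHom_X(E,F),R)\cong\RHom_X(F,E).
\end{equation}
In particular, $\Lambda_\theta$ is maximal Cohen--Macaulay if it is non-zero.

Forgetting the torus action shows that 1 implies 2. For an equivariant
quasi-coherent complex $E$, the weight spaces of $\RHom_X(T,E)$ are the
equivariant complexes $\RHom(\cO(k),E)$ with $k\in W$. So 2 implies that $W$ is a
set of compact generators, and this gives 1.

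Since $X$ is smooth, 2 implies that $\Lambda_\theta$ has finite global dimension.
Conversely, assume 3 and let $F$ be a line bundle. The cone $E$ of
$\RHom_X(T,F)\otimes^{L}_{\Lambda_\theta}T\to F$ is bounded and coherent, and
$\RHom_X(T,E)=0$. By \eqref{eq:duality} we also have $\RHom_X(E,T)=0$, so the
triangle splits. As $F$ is indecomposable and $\RHom_X(T,F)\ne0$, we get $E=0$.
Thus $T$ generates.
\end{proof}

Hence (\textbf R) and (\textbf T) are equivalent. When they hold, we say that $A$ is \emph{full}.

\section{Removal of a corner}\label{sc:corner}

Suppose $\#A>d$. Then there is a corner $v$ such that $A'=A\setminus v$ still spans
$N_\bR$. Otherwise $\Delta$ would be a simplex, and any further point of $A$
would lie on all of its facets. We fix such a $v$ through Section \ref{sc:base},
and write $W'=W_{A'}$. The set $W^0$ consists of those $k\in W'$ whose chamber
meets the slab $\{|\ell_v|<1/4\}$.

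Let $\cT'$ be a regular triangulation of $A'$. Call a facet of the cone over $A'$
\emph{far} if its inner normal is positive on $a_v$, and let $\cY\subset\cT'$ be
the subcomplex lying on the far facets. These are exactly the facets of the cone
over $A$ which do not contain $a_v$. So $v*\cY$ is a triangulation of $A$.

\begin{definition}
A complex $E$ is \emph{admissible at} a basis $\sigma\subset A'$ if, for each weight
$\kappa$ of $E$ at $\sigma$, the parallelepiped $\Pi(\kappa)$ meets the slab.
Let $\cG(\cT')\subset D(\cT')$ be the thick subcategory of objects which are
admissible at every maximal simplex of $\cT'$.
\end{definition}

For $k\in W^0$, the line bundle $\cO(k)$ is admissible at every basis.
Write $a_v=\sum_{i\in\sigma}\lambda_ia_i$, and let $q$ be the least common
denominator of the $\lambda_i$. Then $\gamma=q(\lambda,-1)$ is the circuit of
$\sigma\cup v$, and by \eqref{eq:circuit} the condition on $\kappa$ is
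\begin{equation}\label{eq:adm}
 |\la q\lambda,\kappa\ra-\la\gamma,\theta\ra|<|\gamma|/4 .
\end{equation}
By genericity, this confines $\la q\lambda,\kappa\ra$ to a set of exactly
$\sum_{\lambda_i>0}q\lambda_i$ consecutive integers.

We need the following special case of categorical Kirwan surjectivity.

\begin{theorem}[{Halpern-Leistner \cite[Theorem 2.10]{HL}; see also \cite{BFK}}]\label{th:HL}
Let a torus $H$ act on a smooth quasi-affine variety $U$. Let $S_1,S_2,\dots,S_r$ be
invariant strata, each closed in the complement of the preceding ones. Assume that, in this
complement, $S_j$ is the attracting set of a component $Z_j$ of the fixed locus of a
one-parameter subgroup $\lambda^j$. Let $\eta_j$ be the absolute value of the
$\lambda^j$-weight of $\det N_{S_j/U}$ along $Z_j$, and choose a set $J_j$ of $\eta_j$
consecutive integers. Then the objects $E\in D^b\coh[U/H]$ such that the
$\lambda^j$-weights of $E|_{Z_j}$ lie in $J_j$ for all $j$ form a subcategory, which
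restricts by an equivalence to $D^b\coh[(U\setminus\bigcup S_j)/H]$.
\end{theorem}

\begin{proposition}\label{pr:window}
The restriction $\cG(\cT')\to D(\cY)$ is an equivalence.
\end{proposition}

\begin{proof}
Since $\cT'$ is regular, there is a simple polyhedron
$\{m\mid\la m,a_i\ra\ge\psi_i,\ i\in A'\}$ whose non-empty faces are
$F_\tau=\{\la m,a_i\ra=\psi_i\text{ for }i\in\tau\}$ with $\tau\in\cT'$. The recession cone of
$F_\tau$ is spanned by the inner normals of the facets containing $\tau$. Hence
$\tau\in\cY$ if and only if the linear function $a_v$ is unbounded above on $F_\tau$.

Call $\rho\in\cT'$ \emph{critical} if $a_v=\sum_{i\in\rho}\lambda_ia_i$ with all
$\lambda_i\neq0$. For such $\rho$, put
$$
 \rho^+=\{i\mid\lambda_i>0\},\quad c_\rho=\sum_{i\in\rho}\lambda_i\psi_i,\quad
 \mathcal S_\rho=\{\tau\mid\tau\supset\rho^+,\ \tau\cup\rho\in\cT'\}.
$$
If $\tau\in\mathcal S_\rho$, then the maximum of $a_v$ on $F_\tau$ is $c_\rho$, and it is
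attained exactly on $F_{\tau\cup\rho}$. Conversely, suppose $a_v$ attains its maximum on
$F_\tau$ exactly along $F_{\tau'}$. Then $a_v$ is a combination of the $a_i$ with
$i\in\tau'$, and its coefficients on $\tau'\setminus\tau$ are negative. So
$\tau\in\mathcal S_\rho$, where $\rho$ is the support of this combination.
A simplex contains at most one critical simplex, so the sets $\mathcal S_\rho$
partition $\cT'\setminus\cY$. If $\tau\in\mathcal S_\rho$ is contained in
$\tau_1\in\mathcal S_{\rho_1}$, then $c_{\rho_1}\le c_\rho$. Equality implies
$\tau\cup\rho\subset\tau_1\cup\rho_1$, and hence $\rho_1=\rho$.

Let $S_\rho$ be the union of the orbits indexed by $\mathcal S_\rho$, and order these
strata by increasing $c_\rho$. Each is then closed in the complement of the preceding
ones. It is the attracting set of $Z_\rho=\{x_i=0\text{ for }i\in\rho\}$ for the one-parameter
subgroup $-q\lambda$, and $\eta_\rho=\sum_{i\in\rho^+}q\lambda_i$.
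We may thus apply Theorem \ref{th:HL} with the sets of integers given by \eqref{eq:adm}.

It remains to identify the subcategory. Each weight summand of $E|_{Z_\rho}$ has closed
invariant support, so it is non-zero only if it is non-zero at $p_\sigma$ for some maximal
simplex $\sigma\supset\rho$. Every maximal simplex contains a critical simplex.
The weight conditions along all the $Z_\rho$ therefore define $\cG(\cT')$.
\end{proof}

Together with Lemma \ref{lm:cone}, this gives:

\begin{corollary}\label{cr:window}
$A$ is full if and only if $W^0$ generates $\cG(\cT')$.
\end{corollary}

\section{Minimal complexes and linear programming}\label{sc:lp}

In the next lemma a chamber is labeled by its optimal vertex, as is done for
hyperplane arrangements in \cite{BLPW}.

\begin{lemma}\label{lm:lp}
Let $E\in\cP(W')$ be a minimal complex which is admissible at every basis of $A'$.
Then every $k$ such that $\cO(k)$ occurs in $E$ belongs to $W^0$.
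\end{lemma}

\begin{proof}
We may assume $E\neq0$. For $a\in N_\bR$, let $h(k,a)$ be the maximum of $a$ on
$\overline{\Pi(k)}$. We claim that
\begin{equation}\label{eq:lp}
 \min_{k\text{ occurring in }E}h(k,a)\ \ge\
 \min_{\sigma}\ \min_{\kappa\text{ a weight of }E\text{ at }\sigma}h(\kappa,a).
\end{equation}
Both sides are continuous in $a$, so we may assume that all coordinates of $a$
in all bases are non-zero.

Choose $k$ attaining the left-hand side. By linear programming duality, there is a
basis $\sigma$ with $h(k,a)=h(k|_\sigma,a)$. The function $a$ has a unique maximum
point $m$ on the parallelepiped $\overline{\Pi(k|_\sigma)}$. If $l$ occurs in $E$ and
$l|_\sigma=k|_\sigma$, then
$$
 h(l,a)\le h(k|_\sigma,a)=h(k,a)\le h(l,a).
$$
So $m$ lies in both $\overline{\Pi(l)}$ and $\overline{\Pi(k)}$, and $l=k$.
Thus only copies of $\cO(k)$ contribute to the part of degree $k|_\sigma$ of the fiber
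at $p_\sigma$. The differential on this part vanishes by minimality. Hence $k|_\sigma$
is a weight of $E$ at $\sigma$, which proves \eqref{eq:lp}.

Apply \eqref{eq:lp} with $a=\pm a_v$. By admissibility, every $k$ occurring in $E$
satisfies $\sup_{\Pi(k)}\ell_v>-1/4$ and $\inf_{\Pi(k)}\ell_v<1/4$.
Since $\Pi(k)$ is convex, it meets the slab.
\end{proof}

\section{Preservation of fullness}\label{sc:induction}

The inductive step is the following statement.

\begin{proposition}\label{pr:induction}
Assume that $A'$ is full, and that $B\cup v$ is full for every spanning subset
$B\subset A'$ with $d+1$ elements. Then $A$ is full.
\end{proposition}

\begin{proof}
Since $A'$ is full, any object of $\cG(\cT')$ is the restriction of a minimal complex
$E\in\cP(W')$. By Corollary \ref{cr:window} and Lemma \ref{lm:lp}, it suffices to show
that $E$ is admissible at every basis of $A'$.

Every basis occurs in some regular triangulation, and any two regular triangulations are
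joined by a sequence of flips along circuits \cite[Chapter 7]{GKZ}. So suppose that $E$ is
admissible at all maximal simplices of a triangulation $\cT_1$, and let $\sigma$ be a
maximal simplex created by a flip of $\cT_1$. There are then a set $B\supset\sigma$ with
$d+1$ elements and a circuit $\gamma$ supported in $B$, such that the simplices
$B\setminus i$ with $\gamma_i>0$ belong to $\cT_1$. These simplices form a regular
triangulation $\cT_B$ of $B$.

Let $E_B\in\cP(W_B)$ be obtained from $E$ by setting $x_i=1$ for $i\notin B$.
It has the same weights as $E$ at every basis contained in $B$, so its image in $D(\cT_B)$
lies in $\cG(\cT_B)$. The point $v$ is a corner of $B\cup v$, and this configuration is
full. By Corollary \ref{cr:window}, the image of $E_B$ is generated by $W^0_{B\cup v}$.
Since $\cP(W_B)\to D(\cT_B)$ is fully faithful, $E_B$ itself is generated by
$W^0_{B\cup v}$ in $\cP(W_B)$. It is therefore admissible at every basis of $B$,
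and in particular at $\sigma$.
\end{proof}

\begin{corollary}\label{cr:small}
A configuration with at most $d+1$ elements is full.
\end{corollary}

\begin{proof}
If $\#A=d$, then $W=\bZ^A$. If $\#A=d+1$, then the second assumption of
Proposition \ref{pr:induction} is empty.
\end{proof}

\section{The case of $d+2$ points}\label{sc:base}

Proposition \ref{pr:induction} gives nothing when $\#A=d+2$, and this case needs its own argument.

\begin{proposition}\label{pr:base}
If $\#A=d+2$ and \textup{(\textbf V)} holds, then $A$ is full.
\end{proposition}

The configuration $A'$ has a single circuit $\gamma$ up to sign, and it is full by
Corollary \ref{cr:small}. Write
$$
 W'=W^-\sqcup W^0\sqcup W^+,
$$
where $k\in W^-$ if $\ell_v\le-1/4$ on $\Pi(k)$, and $k\in W^+$ if $\ell_v\ge1/4$ on $\Pi(k)$.
The three sets are $M_v$-invariant. Let $\zeta(k,l)$ be $1$ if $k\le l$ and $0$ otherwise.
Let $\mu$ and $\mu_0$ be the M\"obius functions of the locally finite posets $W'$ and $W^0$.
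We argue in four steps.

\begin{step}\label{st:1}
For $k\in W^-\cup W^0$ and $l\in W^0\cup W^+$, the Euler form of $D(\cY)$
satisfies $\chi(\cO(k),\cO(l))=\zeta(k,l)$.
\end{step}

\begin{proof}
Choose $m\in\Pi(k)$ with $\ell_v(m)<1/4$ and $m'\in\Pi(l)$ with $\ell_v(m')>-1/4$.
Then $f=m-m'-u/2$ satisfies \eqref{eq:sep} on $A'$, and $\la f,a_v\ra<0$.
So for $I=\{i\mid k_i>l_i\}$, the complex $\cY|_I=(v*\cY)|_I$ is contractible by
Lemma \ref{lm:vanishing}, unless $I$ is empty. The claim follows from \eqref{eq:ext}.
\end{proof}

\begin{step}\label{st:2}
$\mu(k,l)=0$ for $k\in W^-$ and $l\in W^+$.
\end{step}

\begin{proof}
By Step \ref{st:1}, the Euler form is unitriangular on $W^0$. So the classes
$[\cO(j)]$ with $j\in W^0$ are linearly independent in $K_0(D(\cY))$, and they span a free
$\bZ[M_v]$-module of rank $\#(W/M)$. Fix $k\in W^-$. By (\textbf V) and
Lemma \ref{lm:rank}, there is a finite relation
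\begin{equation}\label{eq:rel}
 \sum_{m\in M_v}p_m[\cO(k+m)]=\sum_{j\in W^0}n_j[\cO(j)]
\end{equation}
in which not all $p_m$ vanish. Consider the Schur complement
$$
 \bar\zeta(k',l)=\zeta(k',l)-\sum_{j,j'\in W^0}\zeta(k',j)\,\mu_0(j,j')\,\zeta(j',l).
$$
The sum is finite. The function $\bar\zeta$ is invariant under simultaneous translation
by $M_v$, and it vanishes if $k'\in W^0$ or $k'\not\le l$.

Fix $l\in W^+$ and put $g(m)=\bar\zeta(k+m,l)$. Pairing \eqref{eq:rel} with the line
bundles indexed by $W^0\cup W^+$ and using Step \ref{st:1}, we get
$$
 \sum_mp_m\,g(m+m')=\sum_mp_m\,\bar\zeta(k+m,l-m')=0\qquad(m'\in M_v).
$$
The support of $g$ is bounded above in $\bZ^{A'}$. If it is non-empty, it has a
lexicographically largest element $m_1$. Let $m_0$ be lexicographically smallest with
$p_{m_0}\ne0$. Taking $m'=m_1-m_0$ gives $p_{m_0}g(m_1)=0$, a contradiction.
Hence $\bar\zeta$ vanishes on $W^-\times W^+$.

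By block inversion, the restriction of $\mu$ to $W^-\cup W^+$ is the inverse of the
restriction of $\bar\zeta$. So $\mu(k,l)$ is a signed sum of products of values of
$\bar\zeta$ along chains from $k$ to $l$ in $W^-\cup W^+$. Each such chain has a step from
$W^-$ to $W^+$, so each product is zero.
\end{proof}

\begin{step}\label{st:3}
For $k\in W^-$ and $l\in W^+$ with $k<l$, the open interval $(k,l)$ of $W'$ is acyclic.
\end{step}

\begin{proof}
The reduced Euler characteristic of $(k,l)$ is $\mu(k,l)=0$. So it suffices to show that
the total reduced homology of any open interval of $W'$ has dimension at most one.

Since $A'$ is full, $D(\cT')$ is the bounded derived category of finitely generated
contravariant representations of the poset $W'$. The simple representations satisfy
$\Ext^p(S_l,S_k)=\widetilde H^{p-2}((k,l);\bC)$, and they correspond to objects with proper
support. Serre duality gives
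$$
 \Ext^p(S_l,S_k)^*\cong\Ext^{d-p}(S_k,S_{l-\one}),
$$
which vanishes unless $l-\one\le k$. So we may assume that $l=k+e_I$, where $e_I$ is the
indicator vector of a subset $I\subset A'$.

The proper non-empty subsets $J$ of $I$ form a poset whose order complex is a sphere.
Put $b(J)=\la\gamma,k+e_J-\theta\ra$. By \eqref{eq:circuit}, the complement of $(k,l)$
in this poset is the union of
$$
 C_+=\{J\mid b(J)>|\gamma|/4\}\quad\text{and}\quad C_-=\{J\mid b(J)<-|\gamma|/4\}.
$$
If $J\subset J'$, then $|b(J)-b(J')|\le|\gamma|/2$. So no element of $C_+$ is comparable to
an element of $C_-$. Put $I_\pm=\{i\in I\mid\pm\gamma_i>0\}$. If $J\in C_\pm$, then
$J\cap I_\pm$ and $I_\pm$ also lie in $C_\pm$; they differ from $\emptyset$ and $I$ because
$k,l\in W'$. The inclusions $J\supset J\cap I_\pm\subset I_\pm$ show that $C_\pm$ is empty or
contractible. The complement of $(k,l)$ thus has at most two components, each contractible,
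and Alexander duality gives the bound.
\end{proof}

\begin{step}\label{st:4}
$W^0$ generates $D(\cY)$.
\end{step}

\begin{proof}
Fix $l\in W^+$ and put $Q=W^-\cup W^0$. Consider the contravariant representation
$j\mapsto\Hom(\cO(j),\cO(l))$ of $Q$, which is constant on $\{j\in Q\mid j\le l\}$. Its support is
bounded above in $\bZ^{A'}$, so it has a minimal projective resolution. For $k\le l$, the
projective indexed by $k$ occurs in degree $p$ with multiplicity
$$
 \dim\widetilde H_{p-1}(\{j\in Q\mid k<j\le l\};\bC).
$$
Suppose $k\in W^-$. This poset is obtained from the contractible interval $(k,l]$ of $W'$
by deleting the elements $l'\in W^+$. Delete them in decreasing order. At each stage the
link of $l'$ is a join with $(k,l')$, which is acyclic by Step \ref{st:3}.
So the poset is acyclic, and the multiplicity is zero.

We obtain a complex $C=[\cdots\to F_1\to F_0\to\cO(l)]$, in which each $F_p$ is a possibly
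infinite sum of $\cO(j)$ with $j\in W^0$, such that $\Hom(\cO(j),C)$ is exact for all $j\in Q$.
By Lemma \ref{lm:vanishing}, the complex $\Hom(\cO(j),C)$ computes the equivariant
$\RHom(\cO(j),C)$ on $U_{\cT'}$ for every $j\in W'$.

Let $m\in M$ be the inner normal of a far facet, and let $x^m$ be the corresponding monomial
on $\bC^{A'}$. For $j\in W'$ we have $j-nm\in W^-$ when $n\gg0$. Hence
$$
 \RHom(\cO(j),C[x^{-m}])=\varinjlim_n\RHom(\cO(j-nm),C)=0 .
$$
Since $W'$ generates $D(\cT')$, the complex $C$ is exact on $U_{\cT'}\cap\{x^m\ne0\}$.
These open sets cover $U_\cY$. So, on $U_\cY$, the line bundle $\cO(l)$ lies in the localizing
subcategory generated by $W^0$. Being compact, it lies in the thick subcategory generated by $W^0$.

Replacing $\theta$ by $-\theta$ changes $W^0$ into $-W^0$ and $W^+$ into $-W^-$.
After dualizing, we get the same conclusion for $l\in W^-$.
Finally $W'$ generates $D(\cY)$, because it generates $D(\cT')$.
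\end{proof}

Proposition \ref{pr:base} follows from Step \ref{st:4} and Lemma \ref{lm:cone}.

\section{Windows and coamoebas}\label{sc:coamoeba}

Replacing $N$ by the lattice spanned by the $a_i$ divides both sides of (\textbf V) by
the same index, and it does not change the zeros of $E_A$. So in the two lemmas below
we assume that the $a_i$ generate $N$. Then $M=M_\bR\cap\bZ^A$.

Write $n=d-1$, $a_i=(1,\alpha_i)$, $f_c(z)=\sum c_iz^{\alpha_i}$ and
$\ee(t)=\exp(2\pi\sqrt{-1}\,t)$. For $c\in(\bC^\times)^A$, put
$$
 e(c)=(-1)^n\chi\bigl((\bC^\times)^n\setminus\{f_c=0\}\bigr).
$$
We use three known facts.
\begin{enumerate}
\item[(a)] $e(c)\le\Vol(A)$, with equality if and only if $E_A(c)\ne0$ \cite{Es,Am}.
\item[(b)] The quotient of $\bC(s,t)[z^{\pm1},f_c^{-1}]\,z^sf_c^{-t}$ by the images of the
operators $z_j\partial/\partial z_j$ has dimension $e(c)$ over $\bC(s,t)$ \cite{LS,BBKP}.
\item[(c)] If $B\subset A$ spans $N_\bR$, then $E_B$ divides an initial form of $E_A$
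\cite[Chapter 10, Theorem 1.12]{GKZ}. The closed coamoeba of a polynomial contains the
coamoebas of its initial forms \cite{Jo,NS}.
\end{enumerate}

The first lemma is needed only for $\#A=d+2$, where it is essentially the theorem of
Nilsson and Passare \cite{NP}. We give a short proof by Euler characteristics. The polytopes
which occur in it are the closures of the complement components of the lopsided coamoeba
of Forsg\aa rd and Johansson \cite{FJ}.

\begin{lemma}\label{lm:euler}
Assume that $2\la\gamma,\theta\ra\notin\bZ$ for some circuit $\gamma$, and that $E_A(c)\ne0$
whenever $\arg c=2\pi\theta$. Then \textup{(\textbf V)} holds.
\end{lemma}

\begin{proof}
We compute in two ways the compactly supported Euler characteristic of the semialgebraic set
$$
 \Sigma=\Bigl\{(r,z)\in\bR_{>0}^A\times(\bC^\times)^n\Bigm|\sum r_i\,\ee(\theta_i)z^{\alpha_i}=0\Bigr\}.
$$
Projecting to $r$ and using (a), we get $\chi_c(\Sigma)=(-1)^{\#A+n+1}\Vol(A)$.

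On the other hand, absorbing $|z^{\alpha_i}|$ into $r_i$ gives $\Sigma\cong\bR^n\times\Sigma'$.
Here $\Sigma'$ lies over the torus $M_\bR/(M+\bR u)$, with fibers
$\{r\in\bR_{>0}^A\mid\sum r_i\,\ee(\ell_i(m))=0\}$. The numbers $\ee(\ell_i(m))$ never lie on
one real line through $0$, since that would give $2\la\gamma,\theta\ra\in\bZ$. So the fiber is
empty if they lie in a closed half-plane, and it is a relatively open convex set of dimension
$\#A-2$ otherwise.

The first case occurs on the union of the images of the closed chambers. The closed half-planes
containing the $\ee(\ell_i(m))$ form a connected family. So the images of $\overline{\Pi(k)}$ and
$\overline{\Pi(l)}$ in $M_\bR/\bR u$ meet only if $k-l\in\bZ\one$. The locus of empty fibers is
therefore a disjoint union of $\#(W/M)$ compact polytopes, and
$\chi_c(\Sigma)=(-1)^{\#A+n+1}\#(W/M)$.
\end{proof}

The converse rests on the independence of Mellin--Barnes integrals and their relation to
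Euler--Mellin integrals, for which see \cite{Be,BFP}.

\begin{lemma}\label{lm:mellin}
If \textup{(\textbf V)} holds, then $E_A(c)\neq0$ whenever $\arg c=2\pi\theta$.
\end{lemma}

\begin{proof}
Let $k$ run over representatives of $W/M$, and choose $m_k\in\Pi(k)$. For $r\in\bR^A_{>0}$, and for
$\lambda\in N_\bC$ whose real part is interior to the cone over $\Delta$, put
$$
 I_k(r,\lambda)=\ee(\la m_k,\lambda\ra)\int_{M_\bR}
 \exp\Bigl(\la y,\lambda\ra-\sum_ir_i\,\ee(\ell_i(m_k))\,e^{\la y,a_i\ra}\Bigr)dy .
$$
Each $\ee(\ell_i(m_k))$ has positive real part. So the integral converges, and it is analytic in
$r$ and holomorphic in $\lambda$. Moreover
\begin{equation}\label{eq:shift}
 \partial I_k(r,\lambda)/\partial r_i=-\ee(\theta_i)\,I_k(r,\lambda+a_i).
\end{equation}

Suppose that $E_A(c)=0$, where $c_i=r_i^0\,\ee(\theta_i)$. Write $\lambda=(t,s)$. Integration along
$\bR u$ shows that $I_k(r^0,\lambda)$ is $\Gamma(t)$ times the integral of $z^sf_c^{-t}\,dz/z$ over a
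rotated orthant. Take any $\Vol(A)$ elements $\nu$ of the semigroup generated by the $a_i$.
By (a) and (b), integration by parts gives a non-trivial linear relation among the
$I_k(r^0,\lambda+\nu)$, whose coefficients are polynomials in $\lambda$ independent of $k$. The
boundary terms vanish when $\operatorname{Re}\lambda$ is deep inside the cone, and the relation
extends to all $\lambda$ by analyticity. By (\textbf V), the rows of the matrix
$(I_k(r^0,\lambda+\nu))_{k,\nu}$ are therefore linearly dependent.

Fix a real $\lambda$. By \eqref{eq:shift}, some non-trivial combination $\sum b_kI_k(r,\lambda)$ has
vanishing Taylor series at $r^0$, and so it vanishes for all $r$. Take $\xi\in\bR_{>0}^A$ with
$\sum\xi_ia_i=\lambda$. Multiply by $r^\xi$, and integrate over $\log r$ in a linear complement of
$M_\bR$ in $\bR^A$. The double integral becomes a product of Gamma integrals, and we get
$$
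 \prod_i\Gamma(\xi_i)\cdot\sum_kb_k\,\ee(\la k-\theta,\xi\ra)=0 .
$$
Here $\xi$ ranges over a non-empty open subset of a translate of $M_\bR^\perp$, and the $k$ are
distinct modulo $M_\bR$. This contradicts the linear independence of characters.
\end{proof}

\begin{proposition}\label{pr:coamoeba}
\textup{(\textbf V)} implies \textup{(\textbf C)}, and \textup{(\textbf C)} implies \textup{(\textbf L)}.
\end{proposition}

\begin{proof}
If (\textbf V) holds at $\theta$, then it holds in a neighborhood of $\theta$, so Lemma \ref{lm:mellin}
gives (\textbf C). Now assume (\textbf C). After a small change of $\theta$, which affects neither
(\textbf C) nor any $W_B$, we have $2\la\gamma,\theta\ra\notin\bZ$ for all circuits. By (c),
Lemma \ref{lm:euler} applies to every spanning subset $B$ with $d+2$ elements.
\end{proof}

\section{Proof of the main theorem}\label{sc:proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
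Conditions (\textbf R) and (\textbf T) are equivalent by Proposition \ref{pr:indep}. If they hold,
then $D(\cT)\cong\cP(W)$, whose Grothendieck group is free of rank $\#(W/M)$ over $\bZ[M]$.
So Lemma \ref{lm:rank} gives (\textbf V). Proposition \ref{pr:coamoeba} then gives (\textbf C) from
(\textbf V), and (\textbf L) from (\textbf C).

It remains to show that (\textbf L) implies fullness, which we do by induction on $\#A$.
The cases $\#A\le d+2$ are Corollary \ref{cr:small} and Proposition \ref{pr:base}.
If $\#A>d+2$, remove a corner $v$ as in Section \ref{sc:corner}. Condition (\textbf L) passes to
spanning subsets. So $A'$ and all the configurations $B\cup v$ in Proposition \ref{pr:induction}
are full by induction, and that proposition shows that $A$ is full.
\end{proof}

Corollary \ref{cr:nccr} follows, because a non-empty open subset of the torus contains a generic $\theta$.

For Corollary \ref{cr:king}, let $v$ be the point $(1,0)$ and let $\cY$ be the given triangulation of
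the boundary. Then $v*\cY$ is a triangulation of $A$, and $D(\cY)$ is the torus-equivariant derived
category of $Z$. Choose a generic $\theta$ satisfying (\textbf C). The line bundles indexed by
$W^0/M_v$ generate $D^b\coh Z$ by Lemma \ref{lm:cone}. They have no higher extensions, by
\eqref{eq:ext} and Lemma \ref{lm:vanishing}. Since $Z$ is complete, non-zero homomorphisms
define a partial order on them, and any refinement to a total order gives the required collection.

\section{Examples}\label{sc:examples}

If $E_A$ vanishes at a point with argument $2\pi\theta$, then
\begin{equation}\label{eq:dep}
 \sum_ir_i\,\ee(\ell_i(m))\,a_i=0
\end{equation}
for some $m\in M_\bR$ and some non-zero $r\in\bR_{\ge0}^A$. By compactness, the set of $\theta$ for
which \eqref{eq:dep} has a solution is closed. So (\textbf C) holds whenever it has none.

\subsection{Quasi-symmetric weights}

The weights $\beta_i$ are the images of the unit vectors in $\bR^A/M_\bR$. A solution of
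\eqref{eq:dep} has the form $r_i\,\ee(\ell_i(m))=\eta(\beta_i)$, for a non-zero complex-valued linear
form $\eta$. The weights killed by $\eta$ span a proper subspace $F$. On a line not contained in $F$,
all the $\ell_i(m)$ agree modulo $\frac12\bZ$. If the weights on each line add up to zero, then
$$
 \sum\theta_i\beta_i=\sum\ell_i(m)\beta_i\in F+\tfrac12\sum\bZ\beta_i .
$$
So (\textbf C) holds for a dense set of $\theta$. Since (\textbf V) is locally constant, it holds for
every generic $\theta$. This recovers the torus case of the theorems in \cite{SV,HLS} for the
configurations considered here.

\subsection{Bipartite graphs}

Take a connected bipartite graph, and let $A$ consist of the vectors $e_b+e_w$ for its edges $bw$,
in the lattice which they span. Suppose that the edges carry signs $\epsilon_{bw}$ whose product
along every cycle of length $2p$ is $(-1)^{p+1}$. Kasteleyn signs on an outerplanar graph have this
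property, since no cycle encloses a vertex. Choose $\theta$ with $\ee(\theta_{bw})=\epsilon_{bw}$.
The circuits are the cycles with alternating signs, and the condition on $\epsilon$ says that
$\theta$ is generic.

A solution of \eqref{eq:dep} gives a non-zero real matrix $K=(r_{bw}\epsilon_{bw})$, together with
complex left and right null vectors $s$ and $t$ which have no zero entries. Taking real parts of
general multiples, we may assume that $s$ and $t$ are real. The matrix $(s_bK_{bw}t_w)$ has zero row
and column sums, so its support contains a cycle along which its signs alternate. If this cycle has
length $2p$, then the product of the $\epsilon_{bw}$ along it is $(-1)^p$, a contradiction.
Hence (\textbf C) holds.

For the ladder with $r\ge2$ squares, this gives an NCCR of a singularity of dimension $2r+1$ whose
class group has rank $r$. The weights are not quasi-symmetric, because the weight of an inner rung
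is the only weight on its line.

\end{document}
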